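\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathpazo,enumitem}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mbar}{\overline{M}}

\title{Perfect Sampling of Weighted $k$-Colorings\\ up to the Computational Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhandari and Chakraborty (STOC 2020) showed how to sample perfectly from the proper $k$-colorings of a graph of maximum degree $\Delta$ when $k>3\Delta$. We extend their theorem to the optimal number of colors, at every temperature and with arbitrary lists. Let color $c$ have weight $\lambda_v(c)\in[0,1]$ at vertex $v$, and let a monochromatic edge $e$ have weight $\beta_e\in[0,1]$. Our sampler is exact, and runs in expected polynomial time, whenever every vertex $v$ satisfies
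\[
\sum_{c}\lambda_v(c)\ \ge\ \sum_{e\ni v}(1-\beta_e).
\]
Equality is allowed and the degrees may be unbounded. This covers proper colorings with $k\ge\Delta$, list colorings with $|L(v)|\ge\deg(v)$, and the antiferromagnetic Potts model with $k\ge(1-\beta)\Delta$. For $k\ge3$, the last range is exactly the complement of the range in which the problem is known to be NP-hard. The proof extends Mizgerd's spectral analysis of the tree dynamics to soft constraints with no loss in the constant, and treats the case of equality by a counting form of Brooks' theorem.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a simple graph with $n$ vertices, $m$ edges and maximum degree $\Delta$. A map $\chi:V\to[k]$ is a \emph{proper $k$-coloring} if it makes no edge monochromatic. The uniform distribution on proper colorings is the case $\beta=0$ of the \emph{antiferromagnetic Potts model}, in which each monochromatic edge multiplies the weight of $\chi$ by $\beta\in[0,1]$. We ask how many colors are needed to sample from these distributions efficiently.

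For approximate sampling of proper colorings, Jerrum~\cite{Jer} showed that $k>2\Delta$ suffices. Vigoda~\cite{Vig} lowered the constant to $11/6$, and Carlson and Vigoda~\cite{CV} lowered it to $1.809$ for large $\Delta$. Mizgerd~\cite{Miz} recently proved that the Glauber dynamics mixes in polynomial time for all $k\ge\Delta+2$; he also reports an independent proof by Shi and Shao. Less is known for the Potts model. Boban et al.~\cite{Bob} prove optimal mixing when $k\ge(1+\delta)(1-\beta)\Delta$, provided that $\Delta$ is large in terms of $\beta$ and $\delta>0$.

There is a limit to such results. Galanis, Guo, He, \v{S}tefankovi\v{c} and Vigoda~\cite{GGHSV}, extending~\cite{GSV}, show that approximating the partition function is NP-hard when
\begin{equation}\label{eq:hard}
3\le k<(1-\beta)\Delta ,
\end{equation}
even on bipartite graphs. By the usual reduction from counting to sampling, no efficient sampler exists in this range unless $\mathrm{NP}=\mathrm{RP}$.

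\subsection{Perfect sampling}

A \emph{perfect} sampler has exactly the required output distribution, and its running time is measured in expectation. The first ones for colorings used coupling from the past~\cite{PW} with bounding chains. Huber~\cite{Hub} needed $k>\Delta^2+2\Delta$. Bhandari and Chakraborty~\cite{BC} obtained the linear bound $k>3\Delta$, with expected time $\widetilde O(n\Delta^2\log k)$. The constant $3$ was reduced to $8/3+o(1)$ by Jain, Sah and Sawhney~\cite{JSS}, and then to $5/2+o(1)$ by Ding, Liu, Yin and Zhou~\cite{DLYZ}.

G\"obel, Liu, Manurangsi and Pappik~\cite{GLMP} took another route: they convert a bound on the spectral gap of a Markov chain into a perfect sampler. Their reduction gives perfect samplers for proper colorings with $k\ge\Delta+2$ when combined with~\cite{Miz}, and for the Potts model in the range of~\cite{Bob}. A gap remains between these ranges and~\eqref{eq:hard}.

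\subsection{Our contribution}

An \emph{instance} $I$ consists of a graph $G$, a weight $\lambda_v(c)\in[0,1]$ for each vertex $v$ and color $c\in[k]$, and a weight $\beta_e\in[0,1]$ for each edge $e$. We assume $k\ge3$, since colors of weight zero can be added. For $\chi:V\to[k]$ let
\[
w(\chi)=\prod_{v\in V}\lambda_v(\chi(v))\prod_{uv\in E:\ \chi(u)=\chi(v)}\beta_{uv},
\qquad Z(I)=\sum_\chi w(\chi).
\]
If $Z(I)>0$, the target distribution is $\mu=w/Z(I)$. Write $p_e=1-\beta_e$. The \emph{slack} of a vertex $v$ is
\[
s_v=\sum_{c\in[k]}\lambda_v(c)-\sum_{e\ni v}p_e ,
\]
and $I$ is \emph{admissible} if $s_v\ge0$ for all $v$. The input lists all $nk+m$ weights as binary fractions $a/b$. Let $\Lambda$ be $n\lceil\log_2k\rceil$ plus the total bit length of the weights other than $0$ and $1$.

\begin{theorem}[Main result]\label{thm:main}
There is an algorithm, using fair coins, that takes an admissible instance $I$, reports whether $Z(I)=0$, and otherwise outputs a coloring with distribution exactly $\mu$. Its expected running time is polynomial in the length of the input. If $s=\min_v s_v$ is positive, it uses
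\[
O\!\left(\frac ks\,(n+m+k)\,\Lambda\log(nk)\right)
\]
arithmetic operations and coin tosses in expectation.
\end{theorem}

The theorem has the following special cases.
\begin{itemize}
\item \emph{Proper colorings with $k\ge\Delta$.} For $k=\Delta+1$ the bound is $\widetilde O(n^2\Delta^2)$.
\item \emph{List colorings with $|L(v)|\ge\deg(v)$ for every $v$.} Take $\lambda_v=\one_{L(v)}$ and $\beta_e=0$.
\item \emph{The Potts model with $k\ge(1-\beta)\Delta$}, for all $k$, $\beta$ and $\Delta$.
\end{itemize}
The last range is the complement of~\eqref{eq:hard}. So, if $\mathrm{NP}\neq\mathrm{RP}$ and $k\ge3$, the Potts model on graphs of maximum degree $\Delta$ has an efficient perfect sampler \emph{if and only if} $k\ge(1-\beta)\Delta$. To our knowledge, even approximate sampling was not known throughout this range. The gain is in the range of instances: for $k>3\Delta$, the algorithm of~\cite{BC} has a better dependence on $n$ than ours (see Section~\ref{sec:bottleneck}).

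The proof rests on two lemmas.

\begin{lemma}\label{lm:main}
Let $I$ be an instance with $s=\min_vs_v>0$. Then $\Omega=\{\chi:w(\chi)>0\}$ is nonempty, and there is a Markov chain $P$ on $\Omega$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item An element of $\Omega$ can be found with $O(nk+m)$ operations. A step of $P$ takes $O((1+\frac{n+m}k)\log(nk))$ operations in expectation. The whole matrix $P$ can be computed in time $2^{O(\Lambda)}$.
\item $P$ is reversible with respect to $\mu$ and has no negative eigenvalues.
\item The spectral gap of $P$ is at least $s/(k(k-1))$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lm:tight}
Deciding whether $Z(I)=0$ for an admissible instance $I$, and sampling perfectly if $Z(I)>0$, reduce in expected polynomial time to sampling perfectly from instances whose slacks are all at least $1/(20kn^4)$.
\end{lemma}

For positive slack we apply the method of~\cite{GLMP} to the chain of Lemma~\ref{lm:main}. Below, $C$ is a large absolute integer constant.

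\begin{algorithm}[ht]
\caption{\textsc{Sample}$(I)$, for $s>0$}\label{alg}
$\varepsilon\gets2^{-C\Lambda}$;\quad $t\gets\lceil (C+1)\Lambda k^2/s\rceil$;\quad find $\chi_0\in\Omega$\;
With probability $1-\varepsilon$, run $P$ for $t$ steps from $\chi_0$ and output the result\;
Otherwise compute $\mu$ and $\nu=P^t(\chi_0,\cdot)$ exactly, and output a sample from $(\mu-(1-\varepsilon)\nu)/\varepsilon$\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lm:tight}, it is enough to prove the statement for $s>0$. Every $\chi\in\Omega$ has $\mu(\chi)\ge2^{-\Lambda}$. So Lemma~\ref{lm:main}(b,c) and the spectral decomposition of $P$ give
\[
\left|\frac{\nu(\chi)}{\mu(\chi)}-1\right|\le\frac{e^{-ts/k^2}}{\sqrt{\mu(\chi_0)\mu(\chi)}}\le\varepsilon .
\]
Hence $(1-\varepsilon)\nu\le\mu$, and line~3 of Algorithm~\ref{alg} samples from a probability distribution. The output has distribution $(1-\varepsilon)\nu+(\mu-(1-\varepsilon)\nu)=\mu$.

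Lines 1 and 2 obey the claimed bound by Lemma~\ref{lm:main}(a). Line 3 takes expected time at most $(2^\Lambda t)^{C_0}$, for an absolute constant $C_0$. Since $s\ge2^{-\Lambda}$, we have $t\le(C+2)2^{4\Lambda}$. For large $C$ the cost of line~3 is therefore at most $1/\varepsilon$, and it adds $O(1)$ to the expectation.
\end{proof}

\paragraph{The key ideas:} A soft edge can be viewed as a hard edge that is \emph{active} with probability $p_e$. This is the classical representation behind cluster algorithms~\cite{ES,WSK}. Our chain draws the active edges given the current coloring, and then makes a step of Mizgerd's tree dynamics on the active graph.

Mizgerd's analysis credits a vertex with $k$ minus its degree. It does not give a gap here directly, for two reasons. First, the active degree of a vertex is random and may exceed $k$. Second, the analysis bounds from below the squared norm of the generator applied to a function, and averaging over the active edges lowers that norm by a variance. We show that these two effects offset each other. Replacing active degrees by the numbers $\sum_{e\ni v}p_e$ produces a \emph{gain}, and edge by edge this gain is at least the corresponding term in the Efron--Stein bound on the variance (Lemma~\ref{lm:edge}).

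When the slack is zero, we give each vertex a private color of small weight and reject the samples that use one. This is efficient if deleting a vertex increases $Z$ by only a polynomial factor. We prove such a bound except near the uncolorable instances of Brooks' theorem and its list version, and we handle those instances by rescaling their small weights.

\subsection*{Organisation of this paper}
Section~\ref{sec:chain} constructs the chain and proves Lemma~\ref{lm:main}. Section~\ref{sec:tight} proves Lemma~\ref{lm:tight}. Section~\ref{sec:bottleneck} discusses the running time.

\section{The chain $P$ and its spectral gap}\label{sec:chain}

\subsection{Tree flips with hard constraints}

This subsection recalls the material we need from~\cite{Miz}. Let $H$ be a graph with some \emph{marked} vertices. For a real function $f$ on the proper $k$-colorings of $H$, write $\|f\|_H^2=\sum_\chi f(\chi)^2$.

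Fix a pair of colors $\alpha$. The \emph{$\alpha$-components} of a proper coloring $\chi$ are the connected components of $H[\chi^{-1}(\alpha)]$. We identify them with their vertex sets. An $\alpha$-component is \emph{free} if it is a tree with no marked vertex. To \emph{flip} it is to exchange the two colors on it. The colorings reachable from $\chi$ by flipping free $\alpha$-components form an \emph{$\alpha$-cube}, which has one coordinate $\xi_T\in\{\pm1\}$ for each free component $T$. On this cube, $f$ has a Fourier expansion in the characters $\xi_S=\prod_{T\in S}\xi_T$.

Fix a total order on vertex sets in which smaller sets come first. Let $D_{\alpha,T}$ be the operator that keeps, on each $\alpha$-cube, the terms for which $T$ is the first element of $S$. It is zero on cubes where $T$ is not a free component. For fixed $\alpha$, these operators are mutually orthogonal projections. Define
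\[
M^H_\alpha=\sum_T\frac{D_{\alpha,T}}{|T|},\qquad M^H=\sum_\alpha M^H_\alpha,\qquad
J^H_{\alpha,T}(f)=\frac{\|D_{\alpha,T}f\|_H^2}{|T|^2}.
\]
Thus $M^H_\alpha$ multiplies $\xi_S$ by $r(S)=\max_{T\in S}1/|T|$, where $r(\emptyset)=0$. Also $\|M^H_\alpha f\|_H^2=\sum_TJ^H_{\alpha,T}(f)$.

\begin{claim}[Three-color inequality {\cite[Lemma 2.2]{Miz}}]\label{cl:three}
Let $k=3$. For every $3$-colorable graph $H$, every set of marked vertices and every $f$,
\[
\|M^Hf\|_H^2\ \ge\ \sum_{\alpha,T}\frac{|T|+2-|\partial T|}2\,J^H_{\alpha,T}(f),
\]
where $\partial T$ is the set of edges of $H$ with exactly one endpoint in $T$.
\end{claim}

In~\cite{Miz} the right side is written as a sum over Fourier supports. Grouping the supports by their first free component gives the form above. The next lemma is the computation in the proof of~\cite[Theorem~2.1]{Miz}. We repeat it because we need it with marks and with no bound on the degrees.

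\begin{lemma}\label{lm:hard}
For every $k\ge3$, every marked graph $H$ and every $f$,
\[
\|M^Hf\|_H^2\ \ge\ \frac12\sum_{\alpha,T}J^H_{\alpha,T}(f)\sum_{v\in T}\bigl(k-\deg_H(v)\bigr).
\]
\end{lemma}

\begin{proof}
We omit $H$ from the notation. If $\alpha$ and $\alpha'$ are disjoint, then $M_\alpha$ and $M_{\alpha'}$ commute. Both are positive semidefinite, so $\langle M_\alpha f,M_{\alpha'}f\rangle\ge0$. For a triple of colors $\Gamma$ let $M_\Gamma=\sum_{\alpha\subset\Gamma}M_\alpha$. A pair lies in $k-2$ triples, and two distinct intersecting pairs lie together in exactly one. Hence
\[
\|Mf\|^2\ \ge\ \sum_\Gamma\|M_\Gamma f\|^2-(k-3)\sum_\alpha\|M_\alpha f\|^2 .
\]
For each $\Gamma$, fix the set $W=\chi^{-1}(\Gamma)$ and the colors outside $W$, apply Claim~\ref{cl:three} to $H[W]$, and sum over the choices made.

Now consider an $\alpha$-cube and a free component $T$ of it. For $c\notin\alpha$, the number $d_c$ of edges from $T$ to vertices of color $c$ is constant on the cube. The contribution of this cube to $J_{\alpha,T}(f)$ receives the total coefficient
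\[
\sum_{c\notin\alpha}\frac{|T|+2-d_c}{2}-(k-3)=\frac12\Bigl(k|T|-2(|T|-1)-\sum_{c\notin\alpha}d_c\Bigr).
\]
Since $T$ is a tree, $2(|T|-1)+\sum_cd_c=\sum_{v\in T}\deg_H(v)$.
\end{proof}

\subsection{Adding one edge}

For a pair of vertices $e=\{u,v\}$, whether or not it is an edge, put
\[
q^H_e(f)=\sum_{\alpha,T}|T\cap e|\;J^H_{\alpha,T}(f).
\]
The next lemma is the main new estimate. A related comparison, between a graph and the graph with two vertices identified, occurs in the induction that proves Claim~\ref{cl:three} in~\cite{Miz}.

\begin{lemma}\label{lm:edge}
Let $e=\{u,v\}$ be a non-edge of the marked graph $H$, and let $H'=H+e$. Let $f$ be a function on the proper colorings of $H$, and denote its restriction to those of $H'$ also by $f$. Then
\begin{equation}\label{eq:edge}
2\,\|M^Hf-M^{H'}f\|_{H'}^2+q^{H'}_e(f)\ \le\ q^H_e(f).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a proper coloring of $H'$. Its $\alpha$-components in $H$ and in $H'$ are the same unless $\alpha=\{\chi(u),\chi(v)\}$. So at most one $\alpha$ contributes to $(M^Hf-M^{H'}f)(\chi)$, and
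\[
\|M^Hf-M^{H'}f\|_{H'}^2=\sum_\alpha\|M_\alpha^Hf-M_\alpha^{H'}f\|_{H'}^2 .
\]
Fix $\alpha$ and an $\alpha$-cube $Q$ of $H$, and let $Q'=\{\chi\in Q:\chi(u)\ne\chi(v)\}$. Every free component in $H'$ is a union of free components in $H$, so $Q'$ is a union of $\alpha$-cubes of $H'$. It therefore suffices to prove~\eqref{eq:edge} for the contributions of $\alpha$ and $Q$. We may assume $Q'\neq\emptyset$.

Suppose that $u$ and $v$ are not both colored from $\alpha$, or that neither lies in a free component. Then $Q'=Q$, the free components in $H$ and $H'$ agree, and the two sides are equal.

Otherwise let $C_u$ and $C_v$ be the $\alpha$-components of $u$ and $v$ in $H$, where without loss of generality $C_u$ is free. Expand $f$ in the characters $\xi_S$, where $S$ ranges over sets of free components other than $C_u$ and $C_v$. These components are also free in $H'$, so all three terms of~\eqref{eq:edge} split as sums over $S$. Fix $S$, and put $r=r(S)$ and $a=1/|C_u|$. We write $\vee$ for the maximum and $x^+=x\vee0$. All contributions below are divided by $|Q|$.

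\medskip\noindent\emph{Case 1: $C_u=C_v$.} Here $Q'=Q$, and $e$ closes a cycle, so no free component of $H'$ meets $e$. The relevant part of $f$ is $(h+x\xi_{C_u})\xi_S$, on which the two operators differ by $(a-r)^+x\,\xi_{C_u}\xi_S$. The left side of~\eqref{eq:edge} is $2((a-r)^+x)^2$. As $|C_u\cap e|=2$, the right side is at least $2\cdot\one[a>r]\,a^2x^2$.

\medskip\noindent\emph{Case 2: $C_u\ne C_v$ and $C_v$ is not free.} Choose the sign so that $Q'$ is the half of $Q$ with $\xi_{C_u}=1$. Again no free component of $H'$ meets $e$. For the part $(h+x\xi_{C_u})\xi_S$ of $f$, the operators differ on $Q'$ by $(a-r)^+x\,\xi_S$. The left side is $((a-r)^+x)^2$, and the right side is at least $\one[a>r]\,a^2x^2$.

\medskip\noindent\emph{Case 3: $C_u\ne C_v$ and both are free.} Choose the signs so that $Q'$ is the half of $Q$ with $\xi_{C_u}=\xi_{C_v}=:\xi$. In $H'$ the two components merge into one free component, which contains both ends of $e$. Put $b=1/|C_v|$ and $g=1/(|C_u|+|C_v|)$, so that
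\begin{equation}\label{eq:harm}
g/a+g/b=1 .
\end{equation}
The relevant part of $f$ is $(h+x\xi_{C_u}+y\xi_{C_v}+z\xi_{C_u}\xi_{C_v})\xi_S$, which equals $(h+z+(x+y)\xi)\xi_S$ on $Q'$. There the operators differ by $\bigl(((a\vee b)-r)^+z+d\,\xi\bigr)\xi_S$, where
\[
d=\bigl((a\vee r)-(g\vee r)\bigr)x+\bigl((b\vee r)-(g\vee r)\bigr)y .
\]
Put $X=ax$ and $Y=by$. The left side of~\eqref{eq:edge} is at most
\[
\bigl(((a\vee b)-r)^+z\bigr)^2+d^2+\one[g\ge r]\,g^2(x+y)^2,
\]
and the right side is at least
\[
\one[a\vee b>r]\,(a\vee b)^2z^2+\one[a>r]\,X^2+\one[b>r]\,Y^2 .
\]
The terms in $z$ compare as required, so we turn to the others.

If $g\ge r$, then $a,b>r$. Let $\theta=g/a$. By~\eqref{eq:harm} and convexity,
\[
d^2+g^2(x+y)^2=\bigl((1-\theta)X+\theta Y\bigr)^2+\bigl(\theta X+(1-\theta)Y\bigr)^2\le X^2+Y^2 .
\]

If $g<r$, then $d=\theta_1X+\theta_2Y$ with $\theta_1=(1-r/a)^+$ and $\theta_2=(1-r/b)^+$. We have $\theta_1+\theta_2\le1$: this is clear if one of them is zero, and otherwise~\eqref{eq:harm} gives $\theta_1+\theta_2=2-r/g<1$. Hence
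\[
d^2\le\theta_1X^2+\theta_2Y^2\le\one[a>r]\,X^2+\one[b>r]\,Y^2 .\qedhere
\]
\end{proof}

\subsection{Active edges and the definition of $P$}

We return to the instance $I$, and first turn its vertex weights into edge weights. For each color $c$, add a marked vertex $z_c$ whose color is always $c$. Join it to every $v\in V$ by an edge with $p_{vz_c}=1-\lambda_v(c)$. Let $E^+$ be the enlarged edge set. Then
\begin{equation}\label{eq:slack}
w(\chi)=\prod_{e\in E^+}\bigl(1-p_e\one[e\text{ is monochromatic}]\bigr),
\qquad s_v=k-\sum_{e\in E^+:\,e\ni v}p_e .
\end{equation}
For $A\subseteq E^+$, let $\Omega_A$ be the set of $\chi\in[k]^V$ that make no edge of $A$ monochromatic, and let $\pi(A)=\prod_{e\in A}p_e\prod_{e\notin A}(1-p_e)$. Expanding the product in~\eqref{eq:slack} gives
\[
w(\chi)=\sum_A\pi(A)\one[\chi\in\Omega_A].
\]
Give the pair $(\chi,A)$ the weight $\pi(A)\one[\chi\in\Omega_A]$. Conditioned on $\chi$, the \emph{active set} $A$ contains no monochromatic edge, and contains each other edge $e$ independently with probability $p_e$.

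We regard $A$ as a marked graph on $V\cup\{z_1,\dots,z_k\}$. Flips never change a marked vertex. So Lemmas~\ref{lm:hard} and~\ref{lm:edge} apply to functions on $\Omega_A$, extended by zero to the colorings in which some $z_c$ does not have color $c$.

One step of $P$ from $\chi\in\Omega$ is as follows.
\begin{enumerate}
\item Choose a pair of colors $\alpha$ uniformly, and an integer $K\in[n]$ with $\Pr[K\ge j]=1/j$ for $j\in[n]$.
\item Draw the active set $A$ conditioned on $\chi$.
\item In the graph $A$, flip each free $\alpha$-component with at most $K$ vertices independently with probability $1/2$.
\end{enumerate}
For fixed $\alpha$, $K$ and $A$, step 3 acts on functions on $\Omega_A$ as an orthogonal projection. It annihilates $\xi_S$ exactly when some $T\in S$ has $|T|\le K$, and this has probability $r(S)$. Therefore
\begin{equation}\label{eq:P}
P=\mathrm{Id}-\binom k2^{-1}\Mbar,\qquad\text{where }\ \Mbar f(\chi)=\E\bigl[M^Af(\chi)\mid\chi\bigr].
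\end{equation}
Writing $\langle f,g\rangle_w=\sum_\chi w(\chi)f(\chi)g(\chi)$, we have
\begin{equation}\label{eq:form}
\langle f,\Mbar g\rangle_w=\sum_A\pi(A)\langle f,M^Ag\rangle_A .
\end{equation}

\begin{lemma}\label{lm:soft}
If all weights of $I$ are positive, then for every $f:[k]^V\to\mathbb R$,
\[
\|\Mbar f\|_w^2\ \ge\ \frac12\sum_A\pi(A)\sum_{\alpha,T}J^A_{\alpha,T}(f)\sum_{v\in T}s_v .
\]
\end{lemma}

\begin{proof}
By the definition of $\Mbar$,
\begin{equation}\label{eq:var}
\|\Mbar f\|_w^2=\sum_A\pi(A)\|M^Af\|_A^2-\mathcal V,
\qquad \mathcal V=\sum_\chi w(\chi)\Var\bigl(M^Af(\chi)\mid\chi\bigr).
\end{equation}
The Efron--Stein inequality~\cite{EfS} bounds the variance of a function of independent variables by the sum, over the variables, of the expected variance in that variable alone. We apply it to the edges that are not monochromatic under $\chi$. For $B\subseteq E^+\setminus\{e\}$, let $\pi_e(B)$ be the product defining $\pi(B)$ with the factor for $e$ omitted. Summing over $\chi$, and then using Lemma~\ref{lm:edge}, we get
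\begin{align*}
\mathcal V&\le\sum_{e\in E^+}p_e(1-p_e)\sum_{B\not\ni e}\pi_e(B)\,\|M^Bf-M^{B+e}f\|_{B+e}^2\\
&\le\frac12\sum_{e\in E^+}p_e(1-p_e)\sum_{B\not\ni e}\pi_e(B)\bigl(q^B_e(f)-q^{B+e}_e(f)\bigr)\\
&=\frac12\sum_A\pi(A)\sum_{e\in E^+}\bigl(p_e-\one[e\in A]\bigr)q^A_e(f)\\
&=\frac12\sum_A\pi(A)\sum_{\alpha,T}J^A_{\alpha,T}(f)\sum_{v\in T}\bigl(k-s_v-\deg_A(v)\bigr).
\end{align*}
The third line uses $\pi(B)=(1-p_e)\pi_e(B)$ and $\pi(B+e)=p_e\pi_e(B)$. The fourth uses the definition of $q^A_e$ and~\eqref{eq:slack}. Now bound each $\|M^Af\|_A^2$ in~\eqref{eq:var} by Lemma~\ref{lm:hard}. The terms $k-\deg_A(v)$ cancel, and the lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lm:main}}

Let $\tau$ be any coloring of a set $W\subseteq V$, and let $v\in V\setminus W$. Giving $v$ the color $c$ multiplies the weight of $\tau$ by
\[
\lambda_v^\tau(c)=\lambda_v(c)\prod_{u\in N(v)\cap W:\ \tau(u)=c}\beta_{uv}\ \in[0,1],
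\]
where $N(v)$ is the neighborhood of $v$ in $G$. Each factor $\beta_{uv}$ lowers this number by at most $p_{uv}$. Hence
\begin{equation}\label{eq:extend}
\sum_c\lambda^\tau_v(c)\ \ge\ s_v+\sum_{u\in N(v)\setminus W}p_{uv}.
\end{equation}

\begin{enumerate}[label=(\alph*)]
\item As $s>0$, inequality~\eqref{eq:extend} lets us color the vertices greedily while keeping the weight positive. This takes $O(nk+m)$ operations and shows that $\Omega\ne\emptyset$.

To run the chain, keep a list of the vertices of each color. A step needs only the vertices colored from $\alpha$, their edges in $G$, and their edges to the two marked vertices colored from $\alpha$. Each vertex is involved with probability $2/k$, which gives the stated cost.

To compute $P$, enumerate $\chi$, $\alpha$, $K$, the flips, and the status of the at most $\Lambda$ edges with $0<p_e<1$.

\item Reversibility follows from~\eqref{eq:P} and~\eqref{eq:form}. The quadratic form $\langle f,Pf\rangle_w$ is a nonnegative combination of the forms of the projections in step~3, so it is nonnegative.

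\item Suppose first that all weights are positive. Since $\langle f,M^Af\rangle_A=\sum_{\alpha,T}|T|\,J^A_{\alpha,T}(f)$, Lemma~\ref{lm:soft} gives $\|\Mbar f\|_w^2\ge\frac s2\langle f,\Mbar f\rangle_w$. So every nonzero eigenvalue of $\Mbar$ is at least $s/2$. The active set is empty with positive probability, so the chain can make every single-vertex change. Hence the kernel of $\Mbar$ consists of the constants. It follows that for all $f:[k]^V\to\mathbb R$,
\begin{equation}\label{eq:poincare}
\frac s2\,Z(I)\Var_\mu(f)\ \le\ \sum_A\pi(A)\langle f,M^Af\rangle_A .
\end{equation}

In general, replace each zero weight by $\eta>0$. This does not decrease any slack, so~\eqref{eq:poincare} holds for the new instance with the same $s$. The operators $M^A$ do not depend on the weights and $Z(I)>0$, so both sides are continuous as $\eta\to0$. Thus~\eqref{eq:poincare} holds for $I$. By~\eqref{eq:P} and~\eqref{eq:form}, the gap of $P$ is at least $\frac s2\binom k2^{-1}$.\qed
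\end{enumerate}

\section{Instances without slack}\label{sec:tight}

\subsection{Deleting vertices}

For $U\subseteq V$, let $I-U$ be the instance induced on $V\setminus U$. The empty instance has $Z=1$. Deleting a vertex $u$ raises the slack of each neighbor $v$ by $p_{uv}$, so it preserves admissibility.

\begin{lemma}\label{lm:delete}
Let $I$ be admissible.
\begin{enumerate}[label=(\alph*)]
\item $s_v\,Z(I-v)\le Z(I)$ for every vertex $v$.
\item $p_{uv}\,|Z(I-u)-Z(I-v)|\le Z(I)$ for every edge $uv$.
\item Suppose $G$ is connected and $p_e\ge\delta>0$ for all $e$. If $U\ne\emptyset$, then $Z(I-U)>0$, and $Z(I-U-u)\le(n/\delta)Z(I-U)$ for all $u\notin U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from~\eqref{eq:extend}.

For (b), fix a coloring $\tau$ of $V\setminus\{u,v\}$. Let $p=p_{uv}$, $X=\sum_c\lambda^\tau_u(c)$ and $Y=\sum_c\lambda^\tau_v(c)$. By~\eqref{eq:extend}, $X,Y\ge p$. Up to a common factor, $\tau$ contributes $Y$ to $Z(I-u)$ and $X$ to $Z(I-v)$. If, say, $X\le Y$, then its contribution to $Z(I)$ is
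\[
XY-p\sum_c\lambda_u^\tau(c)\lambda_v^\tau(c)\ \ge\ X(Y-p)\ \ge\ p\,(Y-X).
\]
Sum over $\tau$.

For (c), take a path in $G-U$ from $u$ to a vertex $v$ that has a neighbor in $U$. The slack of $v$ in $I-U$ is at least $\delta$. Applying (a) at $v$ and (b) along the path, both in $I-U$, gives the inequality. Iterating it until all vertices are deleted shows that $Z(I-U)>0$.
\end{proof}

\subsection{A counting form of Brooks' theorem}

A \emph{list instance} has $\beta_e=0$ and $\lambda_v=\one_{L(v)}$. It is admissible when $|L(v)|\ge\deg(v)$ for all $v$. The cases in the next proof are those of Lov\'asz's proof of Brooks' theorem~\cite{Lov} and of its list version~\cite{Bor,ERT}; we add the count.

\begin{lemma}\label{lm:brooks}
For a connected admissible list instance $I$, one can decide in polynomial time whether $Z(I)>0$. If it is, then $Z(I-u)\le3n^2Z(I)$ for every vertex $u$.
\end{lemma}

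\begin{proof}
Call a vertex $x$ \emph{good} if one of the following holds.
\begin{enumerate}[label=(G\arabic*)]
\item $|L(x)|>\deg(x)$.
\item $G-x$ is connected, and there are a neighbor $y$ of $x$ and a color $c\in L(x)\setminus L(y)$.
\item There is an induced path $x,y,x'$ such that $L(x)=L(x')$ and $G-x-x'$ is connected.
\end{enumerate}

\emph{Step 1: if $x$ is good, then $Z(I-x)\le n^2Z(I)$.} For (G1) this is Lemma~\ref{lm:delete}(a). For the other two cases, call a proper list coloring of $G-v$ \emph{stuck} if it does not extend to $v$. For each $v$, at most $Z(I)$ colorings of $G-v$ are not stuck. In a stuck coloring, the neighbors of $v$ have distinct colors, and these are exactly the colors of $L(v)$. So for any neighbor $v'$ we may \emph{slide}: give $v$ the color of $v'$, and uncolor $v'$. This maps the stuck colorings of $G-v$ injectively to colorings of $G-v'$.

Let $\tau$ be a stuck coloring of $G-x$. In case (G3), put $c=\tau(x')$. In both cases exactly one neighbor $z$ of $x$ has color $c$. For each possible $z$, fix a path that starts with $x,z$ and ends at $y$, avoiding $x'$ in case (G3). Slide along this path for as long as the coloring is stuck. The first slide gives $x$ the color $c$. If we reach $y$, then $y$ has a neighbor colored outside $L(y)$, or two neighbors of equal color, so the coloring is not stuck.

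Thus the process always ends in a coloring that is not stuck, at one of at most $n$ vertices. By injectivity, each $z$ accounts for at most $nZ(I)$ colorings $\tau$. Hence $Z(I-x)\le(1+n\deg(x))Z(I)\le n^2Z(I)$. By Lemma~\ref{lm:delete}(b), we then have
\begin{equation}\label{eq:two}
Z(I-u)\le2n^2Z(I)
\end{equation}
for all $u$.

\emph{Step 2: if $G$ is $2$-connected, and is neither complete nor an odd cycle, then~\eqref{eq:two} holds for all $u$.} If no vertex satisfies (G1) or (G2), then all lists are equal and $G$ is regular, with degree equal to the list size. If $G$ is an even cycle, then $Z(I)=Z(I-u)=2$. Otherwise the degree is at least $3$. Every $2$-connected regular graph of degree at least $3$ that is not complete has an induced path $x,y,x'$ with $G-x-x'$ connected~\cite{Lov}. So (G3) holds.

\emph{Step 3: either $Z(I)=0$, or~\eqref{eq:two} holds for some $u$.} We use induction on $n$. Suppose some block $B$ of $G$ is neither complete nor an odd cycle. Every list coloring of the vertices outside $B$ leaves an admissible list instance on $B$. Applying Step~2 to each of these and summing gives~\eqref{eq:two} for $u\in B$.

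So assume that every block is complete or an odd cycle and, by Step 1, that no vertex satisfies (G1) or (G2). If $G$ has no cut vertex, then all lists are equal and have size equal to the degree, so $Z(I)=0$.

Otherwise let $B$ be an end block, with cut vertex $z$. The vertices of $B-z$ have a common list $L_B\subseteq L(z)$, whose size is the degree of the regular graph $B$. The number $\kappa$ of colorings of $B-z$ is positive, and each of them uses all of $L_B$ on the neighbors of $z$. Let $I'$ be obtained by deleting $B-z$ and removing $L_B$ from $L(z)$. It is connected and admissible. Moreover $Z(I)=\kappa Z(I')$, and $Z(I-u)=\kappa Z(I'-u)$ for every vertex $u$ of $I'$. Apply the induction hypothesis to $I'$.

By Lemma~\ref{lm:delete}(c), inequality~\eqref{eq:two} forces $Z(I)>0$. So Step 3 is also a polynomial-time decision procedure. Finally, Lemma~\ref{lm:delete}(b) turns~\eqref{eq:two} for one vertex into the bound $3n^2$ for all vertices.
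\end{proof}

\subsection{Proof of Lemma~\ref{lm:tight}}

Let $\delta=1/(10kn^2)$ and $R=2n/\delta$.

\paragraph{Weak edges.} Delete all edges with $p_e<\delta$. This preserves admissibility and does not affect whether $Z=0$. Given a sample from the new instance, accept it with probability $\prod\beta_e$, taken over the deleted edges that it makes monochromatic. An accepted sample has distribution $\mu$, and the acceptance probability is at least $1-m\delta\ge1/2$. Components can be sampled independently. So it remains to treat a connected admissible instance $F$ with at most $n$ vertices and with $p_e\ge\delta$ for all $e$.

\paragraph{Private colors.} Call such an $F$ \emph{balanced} if $Z(F-u)\le R\,Z(F)$ for all $u$. In that case Lemma~\ref{lm:delete}(c) gives $Z(F)>0$ and $Z(F-U)\le R^{|U|}Z(F)$ for all $U$.

For each vertex $v$, add a new color that has weight $h=1/(nR)=1/(20kn^4)$ at $v$ and weight zero elsewhere. The resulting instance has all slacks at least $h$, and its partition function is
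\[
\sum_Uh^{|U|}Z(F-U)\le(1+hR)^nZ(F)\le3Z(F).
\]
A sample from it avoids the new colors with probability at least $1/3$, and conditioned on this it is a sample from $F$. This handles balanced instances. We now distinguish three cases.

\paragraph{Case 1: some weight of $F$ lies in $[\delta,1-\delta]$.} Say this weight is $\lambda_v(c)$, or is $\beta_e$ with $v\in e$. Raising it by $\delta$ gives an admissible instance $F'$ in which $v$ has slack at least $\delta$. Also $Z(F')\le2Z(F)$ and $F'-v=F-v$. By Lemma~\ref{lm:delete}(a), $Z(F-v)\le(2/\delta)Z(F)$. By Lemma~\ref{lm:delete}(b), $Z(F-u)\le\frac{n+1}\delta Z(F)$ for all $u$. So $F$ is balanced.

\medskip
If Case 1 does not apply, call a weight \emph{small} if it is below $\delta$. Every $\beta_e$ is then small. Let $L(v)=\{c:\lambda_v(c)>1-\delta\}$; all other vertex weights are small. Admissibility gives $|L(v)|+k\delta\ge(1-\delta)\deg(v)$. Since $(k+n)\delta<1$, this implies $|L(v)|\ge\deg(v)$. Let $F_0$ be the admissible list instance with these lists.

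For a coloring $\chi$, let $U$ be the set of vertices $v$ that have $\chi(v)\notin L(v)$ or have the same color as an earlier neighbor, in a fixed order of the vertices. Outside $U$, the map $\chi$ is a proper list coloring. Each vertex of $U$ accounts for a different small factor of $w(\chi)$. The same holds after deleting any vertex set $W$, so
\begin{equation}\label{eq:small}
Z(F-W)\le\sum_{U:\,U\cap W=\emptyset}(k\delta)^{|U|}Z(F_0-W-U).
\end{equation}
By Lemma~\ref{lm:brooks}, we can tell which of the next two cases holds.

\paragraph{Case 2: $Z(F_0)>0$.} Lemmas~\ref{lm:brooks} and~\ref{lm:delete}(c) give $Z(F_0-u-U)\le3n^2\,n^{|U|}Z(F_0)$. So~\eqref{eq:small} gives $Z(F-u)\le3n^2(1+k\delta n)^nZ(F_0)$. Also $Z(F)\ge(1-\delta)^nZ(F_0)$. Hence $Z(F-u)\le4n^2Z(F)$, and $F$ is balanced.

\paragraph{Case 3: $Z(F_0)=0$.} The number $j(\chi)$ of small factors in $w(\chi)$ is then at least $1$ for every $\chi$. If no small weight is positive, report $Z=0$. Otherwise let $\eta$ be the largest small weight, and let $F'$ be obtained by multiplying every small weight by $\delta/\eta$. The instance $F'$ is admissible, has all $p_e\ge\delta$, and has a weight equal to $\delta$. So it is balanced by Case~1.

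Sample $\chi$ from $F'$, and accept it with probability $(\eta/\delta)^{j(\chi)-1}$. The weight of $\chi$ in $F$ is $(\eta/\delta)^{j(\chi)}$ times its weight in $F'$, so an accepted sample has the right distribution. It remains to show that $j(\chi)=1$ is not too rare.

Since $Z(F_0)=0$, Lemma~\ref{lm:delete}(b,c) shows that $Z(F_0-u)$ has the same positive value $Z_1$ for all $u$, and that $Z(F_0-U)\le n^{|U|-1}Z_1$ for $U\ne\emptyset$. The rescaled weights are at most $\delta$, so~\eqref{eq:small} also holds for $F'$. Thus
\[
Z(F')\le\frac{Z_1}n\bigl((1+k\delta n)^n-1\bigr)\le2k\delta nZ_1 .
\]
Now take a small weight that was rescaled to $\delta$. If it is $\lambda_v(c)$, add $c$ to $L(v)$ in $F_0$. If it is $\beta_e$ with $v\in e$, delete $e$ from $F_0$. Either change gives $v$ slack at least $1$, so by Lemma~\ref{lm:delete}(a) the new list instance has at least $Z_1$ colorings. Because $Z(F_0)=0$, each of them has the chosen weight as its only small factor. Each therefore has weight at least $\delta(1-\delta)^n\ge\delta/2$ in $F'$. So $Z(F)>0$, and a sample is accepted with probability at least $1/(4kn)$.

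\medskip
Every instance constructed above has polynomial bit length, and every rejection step has polynomially many rounds in expectation. This proves Lemma~\ref{lm:tight}.\qed

\section{Bottleneck for achieving nearly linear time}\label{sec:bottleneck}

The condition on the number of colors in Theorem~\ref{thm:main} is best possible, but the running time probably is not. One would like expected time $n\cdot\mathrm{poly}(\Delta,\log n,\log k)$ for all $k\ge\Delta+1$, as~\cite{BC} achieve for $k>3\Delta$. We do not prove this, and our argument falls short in two places.

First, Lemma~\ref{lm:main} gives only a spectral gap. Passing from a gap to a mixing time costs a factor $\log(1/\min_{\chi\in\Omega}\mu(\chi))$, which is in general at least linear in $n$. The natural remedy is a log-Sobolev inequality with polynomial dependence on $k/s$, but Lemma~\ref{lm:soft} is a statement about quadratic forms and does not supply one.

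Second, the correction in Algorithm~\ref{alg} takes exponential time, so the chain must run until its error is exponentially small. Even with faster mixing, a cheaper correction would be needed.

\end{document}
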